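\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\Disk}{{\mathbb D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\Cont}{{\rm Cont}}
\renewcommand{\Im}{{\rm Im}\,}

\begin{document}

\title{Natural length and local times for SLE curves, simultaneously in $\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Drive chordal $SLE_\kappa$ for all $\kappa$ by one Brownian motion. We show that with probability one every curve with $0<\kappa\le4$ has Hausdorff dimension $1+\kappa/8$ and positive, locally finite Minkowski content, and that the natural parametrization is continuous in $\kappa<4$. The value $4$ is sharp. We also show that for $\kappa<8$ the curve has a local time on all smooth arcs at once. The main tool is a concentration inequality whose proof uses no two-point estimate.
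\end{abstract}

\section{Introduction}

The Schramm-Loewner evolution ($SLE_\kappa$) turns a Brownian motion into a random planar curve. For $0<\kappa<8$ the curve has dimension $d=1+\kappa/8$, and its $d$-dimensional Minkowski content is the natural notion of length along it. Both facts were proved by second moment arguments. This is the main reason for the interest in the two-point Green's function, which Lawler and Rezaei \cite{LR2} determined up to constants. Such arguments treat one value of $\kappa$ at a time, and they measure the curve against one set at a time. In this paper we replace the two-point estimate by a concentration inequality. We use it to find the range in which the length exists for all $\kappa$ at once, and to slice the length along all smooth arcs at once.

We first recall the definitions and the known results; see \cite{Law} for background. Let $U_t$ be a standard Brownian motion with filtration $\F_t$, let $a=2/\kappa$, and solve
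\[ \partial_tg_t(z)=\frac a{g_t(z)-U_t},\qquad g_0(z)=z, \]
up to the lifetime $T_z$. Then $g_t$ maps $H_t=\{z\in\Half:T_z>t\}$ conformally onto the upper half-plane $\Half$. Let $f_t=g_t^{-1}$. We say that the \emph{trace exists} if $\gamma(t)=\lim_{y\downarrow0}f_t(U_t+iy)$ exists and is continuous in $t$. In that case $H_t$ is the unbounded component of $\Half\setminus\gamma[0,t]$. Rohde and Schramm \cite{RS} proved this, and showed that for each fixed $\kappa<8$ the trace exists with probability one. We use \emph{the same $U$ for all $\kappa$}, and add a superscript $\kappa$ or $a$ when needed. The curve $\sqrt\kappa\,\gamma^\kappa$ is the trace driven by $\sqrt\kappa\,U$ in Schramm's normalization.

The Minkowski content of a bounded set $V$ is
\[ \Cont_d(V)=\lim_{r\downarrow0}r^{d-2}\,\Area\{z:\dist(z,V)<r\}, \]
if the limit exists. For fixed $\kappa<8$, Beffara \cite{Bf} proved that $\gamma$ has Hausdorff dimension $d$. Lawler and Rezaei \cite{LR1} proved that $\Cont_d(\gamma[0,t])$ exists and is a constant multiple of the natural parametrization of \cite{LS,LZ}. The null sets in these theorems depend on $\kappa$. Our first theorem removes this dependence.

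\begin{theorem}\label{main}
With probability one, the following holds for all $\kappa\in(0,4]$. The trace $\gamma^\kappa$ is a simple curve, and there is an increasing homeomorphism $t\mapsto\Theta^\kappa_t$ of $[0,\infty)$ such that for all $0\le s<t$,
\[ \Cont_{1+\kappa/8}(\gamma^\kappa[s,t])=\Theta^\kappa_t-\Theta^\kappa_s,\qquad \dim_H\gamma^\kappa[s,t]=1+\frac\kappa8 . \]
Moreover, $(\kappa,t)\mapsto\Theta^\kappa_t$ is locally H\"older continuous on $(0,4)\times[0,\infty)$, and the naturally parametrized curves $\gamma^\kappa\circ(\Theta^\kappa)^{-1}$ are jointly continuous there.
\end{theorem}

The conclusion fails on every subinterval of $(4,8)$. To say this without assuming that there is a trace, let $\Lambda^\kappa_t=\bigcup_{s\le t}\Half\cap\partial H^\kappa_s$. This set lies in $\gamma^\kappa[0,t]$ whenever the trace exists.

\begin{theorem}\label{sharp}
With probability one, there is a dense $G_\delta$ set of $\kappa\in(4,8)$ for which $\Lambda_t^\kappa$ has upper box dimension $2$ for every $t>0$. For these $\kappa$ its upper $d$-dimensional Minkowski content is infinite.
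\end{theorem}

Next we vary the set against which the curve is measured. A \emph{smooth arc} is the image of a $C^\infty$ embedding of $[0,1]$ in $\Half$. We give such arcs the $C^\infty$ topology.

\begin{theorem}\label{local}
Fix $\kappa\in(0,8)$. With probability one, for every smooth arc $\Gamma$ and every $t<\infty$ the local time
\[ L_t(\Gamma)=\lim_{r\downarrow0}r^{d-2}\,{\rm length}\{z\in\Gamma:\dist(z,\gamma[0,t])<r\} \]
exists and is finite, and it is continuous in $(t,\Gamma)$. In particular, $\gamma[0,t]$ meets every smooth arc in a set of finite $(\kappa/8)$-dimensional Hausdorff measure. With probability one, these statements hold for all $\kappa\le4$ simultaneously.
\end{theorem}

The convergence is uniform over the parallel cross-sections $\Gamma_x$ of any closed rectangle in $\Half$. By Fubini's theorem, the natural length of $\gamma[0,t]$ in the rectangle is $\int L_t(\Gamma_x)\,dx$. Thus the natural length projects to a measure with a continuous density, and no direction is exceptional.

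Theorems \ref{main} and \ref{local} come from one estimate. Call a measure $\sigma$ on $\{z\in\Half:|z|\le1\}$ \emph{$\alpha$-admissible} if, for every $\rho>0$, it gives mass at most $\rho^\alpha$ to each disk of radius $\rho$ and to the strip $\{\Im z\le\rho\}$. For $0\le t\le\infty$ let
\[ \Delta_t(z)=\dist(z,\gamma[0,t]\cup\R),\qquad \Theta_t(\sigma;r)=r^{d-2}\,\sigma\{z:\Delta_t(z)<r\}. \]

\begin{theorem}\label{conc}
Let $I\subset(1/4,\infty)$ be compact, and suppose that $\alpha>2-d$ for all $a\in I$. There exist $\theta>0$ and $C<\infty$ such that the following holds for each $a\in I$ and each $\alpha$-admissible $\sigma$. With probability one $\Theta_t(\sigma)=\lim_{r\downarrow0}\Theta_t(\sigma;r)$ exists for all $t$, and for $0<r\le1$,
\[ \Prob\Big\{\sup_{0\le t\le\infty}\ \sup_{\rho\le r}|\Theta_t(\sigma;\rho)-\Theta_t(\sigma)|>r^\theta\Big\}\le C\exp(-r^{-\theta}). \]
\end{theorem}

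Earlier work on the dependence on $\kappa$ concerns the trace in the capacity parametrization. Johansson Viklund, Rohde and Wong \cite{JRW} proved simultaneous existence and continuity for $\kappa<8(2-\sqrt3)$, and Friz, Tran and Yuan \cite{FTY} reached $\kappa<8/3$. We need this for $\kappa<4$ and include a proof as an auxiliary step. Uniform convergence of curves gives no control on their dimension or content, and that control is what Theorem \ref{conc} provides. For fixed $\kappa$, two-point estimates appear in \cite{Bf,LW,LZ,LR2}. Higher moments and exponential integrability of the content are treated in \cite{RZ,Z2}, and its description as a Hausdorff measure in \cite{O,Z1}. Statements like Theorem \ref{local} are known for Brownian motion \cite{BK} and for random fractals with spatial independence \cite{PR,SS}. We take from \cite{PR,SS} the scheme of combining a large deviation bound with a net of parameters. The difficulty for $SLE$ is to obtain such a bound without spatial independence.

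We will use the following notation. For $t<T_z$ let
\[ Z_t=g_t(z)-U_t,\qquad S_t=\sin\arg Z_t,\qquad \Upsilon_t=\frac{\Im Z_t}{|g_t'(z)|},\qquad s_t=\int_0^t\frac{du}{|Z_u|^2}, \]
and let $\Upsilon_\infty=\Upsilon_{T_z-}$. We call $s_t$ the \emph{clock} of $z$. The Loewner equation gives
\begin{equation}\label{flow}
\Im Z_t=e^{-as_t}\,\Im z,\qquad g_t'(z)=\exp\Big(-a\int_0^t\frac{du}{Z_u^2}\Big),\qquad d\log\Upsilon_t=-2aS_t^2\,ds_t .
\end{equation}
The conformal radius of $H_t$ at $z$ is $2\Upsilon_t$, so by Koebe's theorem
\begin{equation}\label{koebe}
\Upsilon_t/2\le\dist(z,\partial H_t)\le2\Upsilon_t .
\end{equation}
If the trace exists, then $\Delta_t(z)=\dist(z,\partial H_t)$ for $t<T_z$, and $\Delta_t(z)$ is constant from time $T_z$ on.

Here is the idea behind Theorem \ref{conc}, with $\sigma$ equal to area. As in \cite{LS}, we integrate one-point martingales over $z$. We then bound the quadratic variation of the integral directly.
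\begin{itemize}
\item The martingale attached to $z$ hardly moves while $S_t(z)$ is small.
\item Points at which $S_t$ is not small lie near the hyperbolic geodesic from $\gamma(t)$ to infinity. At any one time they make up a polynomially small part of the $r$-neighborhood of the curve.
\item The Cauchy-Schwarz inequality now bounds the change in the approximate content between scales $r$ and $r/e$ by a power of $r$ \emph{times the approximate content itself}. This inequality can be iterated, so no prior bound on the second moment is needed.
\end{itemize}
Theorem \ref{sharp} has a different cause. When $\kappa>4$ the curve closes off bubbles, and just before it does so the flow is extremely sensitive to $\kappa$. Varying $\kappa$ gives the curve an unlimited number of almost independent attempts to enter a bubble and fill it.

\section{Proof of the theorems}

Throughout, $a$ ranges over a compact set $I\subset(1/4,\infty)$. Unless we say otherwise, the constants $c,C$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $I$ and on the exponents that have been fixed. We begin with two one-point estimates. The first is a variant of the martingale computations in \cite{RS}.

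\begin{lemma}\label{super}
Suppose that $0<\lambda<4a-1$ on $I$. There is $c_0>0$ such that $S_t^\lambda$ and $S_t^\lambda e^{c_0s_t}$, $t<T_z$, are local supermartingales. If also $\lambda\le2$ and $\tau$ is a stopping time, then on $\{\tau<T_z\}$,
\begin{equation}\label{move}
\E\big[\,(1\wedge\log[\Delta_\tau(z)/\Delta_\infty(z)])^2\mid\F_\tau\big]\le C\,S_\tau^\lambda .
\end{equation}
\end{lemma}

\begin{proof}
By It\^o's formula, $\vartheta_t=\arg Z_t$ satisfies
\begin{equation}\label{angle}
d\vartheta_t=(1-2a)\sin\vartheta_t\cos\vartheta_t\,ds_t+S_t\,|Z_t|^{-1}\,dU_t .
\end{equation}
Hence the drift of $S_t^\lambda$ is
\[ -\frac\lambda2\big[(4a-1-\lambda)(1-S_t^2)+S_t^2\big]S_t^\lambda\,ds_t\le-c_0\,S_t^\lambda\,ds_t . \]
This gives the first assertion, and also $\E[\int_\tau^{T_z}S_t^\lambda\,ds_t\mid\F_\tau]\le S_\tau^\lambda/c_0$. If $\lambda\le2$, then \eqref{flow} yields $\E[\log(\Upsilon_\tau/\Upsilon_\infty)\mid\F_\tau]\le CS_\tau^\lambda$. It therefore suffices to show that for $\tau\le t<T_z$,
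\[ \log(\Upsilon_\tau/\Upsilon_t)\ge2\log\cosh\big(\tfrac12\log[\Delta_\tau/\Delta_t]\big). \]

Translate and scale so that $z=0$ and $\Delta_\tau=1$, and let $x=\Delta_t$. The left side is the expected value of the Green's function of $H_\tau$, with logarithmic pole at $0$, at the point where a planar Brownian motion from $0$ leaves $H_t$. It does not increase if we replace $H_\tau$ by the unit disk $\Disk$, and $H_t$ by the component $D$ of $H_t\cap\Disk$ containing $0$. The domain $D$ is simply connected and omits a point of modulus $x$. By Pick's form of the Koebe theorem, its conformal radius is at most $4x/(1+x)^2$. This is the inequality claimed.
\end{proof}

For fixed $a$ the next lemma, with some positive error exponent, is due to Lawler and Rezaei \cite{LR1}. We give a version of their argument because we need constants that are uniform in $a$.

\begin{lemma}\label{one}
There is $\hat c=\hat c(a)\asymp1$ such that if $\tau$ is a stopping time, then on $\{\tau<T_z\}$ and for $r\le c\Upsilon_\tau$,
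\[ \Prob\{\Delta_\infty(z)<r\mid\F_\tau\}=\hat c\,(r/\Upsilon_\tau)^{2-d}\,S_\tau^{4a-1}\,\big[1+O(\sqrt{r/\Upsilon_\tau})\big]. \]
\end{lemma}

\begin{proof}
By the Markov property and scaling, we may consider $SLE_\kappa$ in a simply connected domain with $\tau=0$ and $\Upsilon_0=1$. Change time so that $\Upsilon_t=e^{-2at}$. By \eqref{angle}, the angle becomes a Brownian motion with drift $(1-2a)\cot\vartheta$, killed at $\{0,\pi\}$. Weighting by the local martingale $\Upsilon_t^{d-2}S_t^{4a-1}$ changes the drift to $2a\cot\vartheta$. The weighted diffusion does not reach $\{0,\pi\}$, and its transition density from $\vartheta_0$ is
\[ c_a\sin^{4a}\vartheta\ \sum_{n\ge0}e^{-n(n+4a)t/2}P_n(\cos\vartheta_0)P_n(\cos\vartheta),\qquad c_a^{-1}=\int_0^\pi\sin^{4a}\vartheta\,d\vartheta. \]
Here the $P_n$ are the orthonormal Gegenbauer polynomials of index $2a$, which satisfy $P_0=1$ and $|P_n|\le P_n(1)\le C(1+n)^{2a}$. Undoing the weighting, we find for $\rho\le1/2$ that the angle at the time $\Upsilon$ reaches $\rho$ has the subprobability density
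\begin{equation}\label{dens}
\rho^{2-d}\,S_0^{4a-1}\,c_a\sin\vartheta\;[1+O(\rho)].
\end{equation}

Let $p(\vartheta,x)$ be the probability that $SLE_\kappa$ in $2\Disk$, with initial angle $\vartheta$ at the origin, comes within distance $x$ of the origin. Put
\[ \phi(x)=x^{d-2}\,c_a\int_0^\pi p(\vartheta,x)\sin\vartheta\,d\vartheta . \]
By \eqref{koebe} and \eqref{dens}, $\phi(x)\asymp1$ for small $x$.

Let $x$ be small, $r\le x^2$, and $\rho=(1\pm Cx)r/x$. Stop the curve when $\Upsilon=\rho$, and map the remaining domain onto $2\Disk$ with $z\mapsto0$. By the distortion theorem, the image of the disk of radius $r$ about $z$ lies in $x\Disk$ for the plus sign and contains $x\Disk$ for the minus sign. So \eqref{dens} gives
\begin{equation}\label{ren}
\Prob\{\Delta_\infty(z)<r\}=r^{2-d}\,S_0^{4a-1}\,\phi(x)\,[1+O(x)].
\end{equation}
Apply this in $2\Disk$ and integrate against $c_a\sin\vartheta_0\,d\vartheta_0$. We get $\phi(r)=\phi(x)[1+O(x)]$ for all $r\le x^2$. Hence $\hat c=\phi(0+)$ exists and $\phi(x)=\hat c\,[1+O(x)]$. Now take $x=\sqrt r$ in \eqref{ren}.
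\end{proof}

The next proposition is the main step. It compares neighboring scales, with an error proportional to
\[ A(r)=1+\sup_{\rho\ge r}\Theta_\infty(\sigma;\rho). \]
Since $\sigma$ has mass at most one, we have the trivial bound $A(r)\le2/r$ for $r\le1$.

\begin{proposition}\label{step}
Under the assumptions of Theorem \ref{conc}, there is $\epsilon>0$ such that for $0<r\le1$, except on an event of probability $C\exp(-r^{-\epsilon})$,
\begin{equation}\label{stepeq}
\sup_t\ \sup_{r/e\le\rho\le r}|\Theta_t(\sigma;\rho)-\Theta_t(\sigma;r)|\le C\,r^\epsilon A(r).
\end{equation}
\end{proposition}

\begin{proof}
Choose $q,\beta\in(0,1/2]$ with $2q<4a-1$ and $\alpha\ge2-d+2\beta$ on $I$. Let $\epsilon=\beta q/20$, and use Lemma \ref{super} with $\lambda=2q$. We may assume that $r$ is small. Write $A=A(r)$ and $w=r^\epsilon$, and smooth the indicator function by setting
\[ \chi(x)=\frac1w\int_0^w1\{x<e^u\}\,du,\qquad \Phi_t(\rho)=\rho^{d-2}\int\chi(\Delta_t(z)/\rho)\,d\sigma(z). \]
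Fix $\rho\in[e^{-2}r,r]$, and let
\[ F_t(z)=\rho^{d-2}\chi(\Delta_t(z)/\rho)-r^{d-2}\chi(\Delta_t(z)/r), \]
\[ m_t(z)=\E[F_\infty(z)\mid\F_t]=m_0(z)+\int_0^th_u(z)\,dU_u . \]
The It\^o representation is a linear isometry, so $h$ can be taken jointly measurable, and the martingale $M_t=\int m_t\,d\sigma$ has integrand $\int h_t\,d\sigma$.

We sort the points by their current conformal radius. For $j\ge0$ let
\[ r_j=e^{-j},\qquad D_j(t)=\{z:t<T_z,\ r_{j+1}<\Upsilon_t(z)\le r_j\}. \]
Once $t\ge T_z$ or $\Upsilon_t(z)\le r/20$, the process $F_t(z)$ is constant, so that $m_t(z)=F_t(z)$ and $h_t(z)=0$. We therefore only consider the $O(\log(1/r))$ values of $j$ with $r_j\ge r/20$. For these, \eqref{koebe} gives
\begin{equation}\label{mass}
\sigma\{z:\Upsilon_\infty(z)\le r_j\}\le C\,r_j^{2-d}A .
\end{equation}

\emph{Estimates for one point.} Let $b_j=w^{-1}r_j^{d-2}(r/r_j)^{1/2}$. We claim that if $\tau$ is a stopping time, then on the event $\{z\in D_j(\tau)\}$,
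\begin{equation}\label{pt}
|m_\tau-F_\tau|\le Cb_jS_\tau^q,\qquad \E\Big[\int_\tau^\infty1\{z\in D_j(t)\}\,h_t^2\,dt\ \Big|\ \F_\tau\Big]\le Cb_j^2S_\tau^{2q}.
\end{equation}
Let $C_1$ be a large constant. If $r_j\le C_1r$, then $|F_\infty-F_\tau|\le Cb_j(1\wedge\log[\Delta_\tau/\Delta_\infty])$, and both bounds follow from \eqref{move}.

If $r_j>C_1r$, then $F_\tau=0$. When Lemma \ref{one} is applied to the two parts of $F_\infty$, the leading terms cancel, and we get $|m_\tau|\le Cb_jS_\tau^{2q}$. Let $\tau'$ be the time at which $z$ leaves $D_j$. The same bound holds at $\tau'$ if $\tau'<T_z$, and otherwise $m_{\tau'}=0$. The conditional expectation in \eqref{pt} is therefore at most
\[ \E[m_{\tau'}^2\mid\F_\tau]\le Cb_j^2\,\E[S_{\tau'}^{2q};\tau'<T_z\mid\F_\tau]\le Cb_j^2S_\tau^{2q}. \]
This proves \eqref{pt}.

Now consider the weighted quadratic variation
\[ V_j(z)=b_j^{-2}\int_0^\infty1\{z\in D_j(t)\}\,S_t^{-q}\,h_t^2\,dt . \]
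Given any stopping time $\tau$ and an integer $k\ge0$, apply \eqref{pt} at the first time $t\ge\tau$ with $z\in D_j(t)$ and $S_t\le e^{-k}$. It shows that the times after $\tau$ with $e^{-k-1}<S_t\le e^{-k}$ contribute at most $Ce^{-kq}$ to the conditional expectation of $V_j(z)$. Summing over $k$, the conditional expectation of the part of $V_j(z)$ after $\tau$ is at most $C$. By Khasminskii's lemma, $\E\exp(cV_j(z))\le2$. Hence
\[ \E\int V_j\,1\{V_j>r^{-2\epsilon}\}\,d\sigma\le C\exp(-cr^{-2\epsilon}). \]
Also $V_j(z)=0$ unless $\Upsilon_\infty(z)\le r_j$. By Markov's inequality and \eqref{mass}, except on an event of probability $C\exp(-cr^{-2\epsilon})$,
\begin{equation}\label{Vbound}
\int V_j\,d\sigma\le C\,r^{-2\epsilon}\,r_j^{2-d}A\qquad\mbox{for all }j.
\end{equation}

\emph{Few points matter at any one time.} We claim that, except on an event of probability $\exp(-r^{-\epsilon})$,
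\begin{equation}\label{active}
\int_{D_j(t)}S_t^q\,d\sigma\le C\,r^{-\epsilon}\,r_j^{2-d+\beta q}A\qquad\mbox{for all }j,t.
\end{equation}
Let $B$ be the set of $z$ with $\sup_tS_t^{2q}e^{c_0s_t}\ge\exp(2r^{-\epsilon})$. By Lemma \ref{super}, $\E\,\sigma(B)\le\exp(-2r^{-\epsilon})$. So we may assume that $\sigma(B)\le\exp(-r^{-\epsilon})$.

Suppose that $|z|\le1$, $z\in D_j(t)\setminus B$ and $S_t(z)\ge r_j^\beta$. Then $s_t\le Cr^{-\epsilon}$ and $\Im z\ge r_{j+1}$. By \eqref{flow}, $Z_t(z)$ lies in
\[ \{\zeta\in\Half:\ \sin\arg\zeta\ge r_j^\beta,\ \ \exp(-Cr^{-\epsilon})\le\Im\zeta\le1\}. \]
This region can be covered by $Cr^{-\epsilon}r_j^{-\beta}$ hyperbolic disks of radius one. If the preimage of such a disk under $Z_t$ meets $D_j(t)$, then it has diameter at most $Cr_j$ by the distortion theorem, and so has mass at most $Cr_j^\alpha$. Using \eqref{mass} for the points with $S_t<r_j^\beta$, we see that the integral in \eqref{active} is at most
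\[ \sigma(B)+Cr^{-\epsilon}r_j^{\alpha-\beta}+Cr_j^{\beta q}\,r_j^{2-d}A . \]
Since $\alpha-\beta\ge2-d+\beta$, this proves \eqref{active}.

\emph{The quadratic variation.} Assume \eqref{Vbound} and \eqref{active}. By the Cauchy-Schwarz inequality in $z$,
\begin{align*}
\int_0^\infty\Big(\int_{D_j(t)}h_t\,d\sigma\Big)^2dt&\le b_j^2\int V_j\,d\sigma\ \cdot\ \sup_t\int_{D_j(t)}S_t^q\,d\sigma\\
&\le C\,r^{-5\epsilon}\,(r/r_j)\,r_j^{\beta q}A^2\le C\,r^{15\epsilon}A^2 .
\end{align*}
Summing over $j$ gives $\langle M\rangle_\infty\le r^{14\epsilon}A^2$. For each fixed $x$, the exponential martingale inequality gives
\[ \Prob\Big\{\sup_t|M_t-M_0|\ge r^{6\epsilon}x,\ \langle M\rangle_\infty\le r^{14\epsilon}x^2\Big\}\le2\exp(-r^{-2\epsilon}/2). \]
Let $x$ run over the powers of two in $[1,4/r]$. We conclude that $\sup_t|M_t-M_0|\le2r^{6\epsilon}A$, except on a further event of probability $C\exp(-cr^{-2\epsilon})$.

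By \eqref{pt}, \eqref{active} and Fubini's theorem, for all rational $t$,
\[ \Big|M_t-\int F_t\,d\sigma\Big|\le C\sum_jr^{-2\epsilon}(r/r_j)^{1/2}r_j^{\beta q}A\le r^{6\epsilon}A . \]
Admissibility gives $|\int F_0\,d\sigma|\le Cr^{d-2+\alpha}\le r^{6\epsilon}$. Since $\int F_t\,d\sigma=\Phi_t(\rho)-\Phi_t(r)$ is continuous in $t$, we obtain
\begin{equation}\label{smooth}
\sup_t|\Phi_t(\rho)-\Phi_t(r)|\le5r^{6\epsilon}A .
\end{equation}

Finally we remove the smoothing. The event in \eqref{active} does not depend on $\rho$. So, except on an event of probability $C\exp(-r^{-\epsilon})$, \eqref{smooth} holds for all $\rho_i=re^{-iw}$ with $0\le i\le2/w$. If $\rho_{i+1}\le\rho\le\rho_i$, then
\[ e^{-2w}\,\Phi_t(\rho_{i+2})\le\Theta_t(\sigma;\rho)\le e^w\,\Phi_t(\rho_i). \]
As $\Phi_t(\rho_i)\le CA$ and $w=r^\epsilon$, this gives \eqref{stepeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conc}]
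Let $x_n=r^{\epsilon/2}e^{-n}$. Except on an event of probability $C\exp(-r^{-\epsilon^2/2})$, \eqref{stepeq} holds at every scale $x_n$, $n\ge0$. Then $A(x_{n+1})\le(1+Cx_n^\epsilon)A(x_n)$, and hence
\[ \sup_nA(x_n)\le CA(x_0)\le Cr^{-\epsilon/2}. \]
Insert this in \eqref{stepeq} and sum over the $n$ with $x_n\le er$. We see that $\Theta_t(\sigma;\rho)$ converges uniformly in $t$, with error at most $Cr^{\epsilon/2}$ for $\rho\le r$. The theorem follows with $\theta=\epsilon^2/2$.
\end{proof}

Since $\Theta_t(\sigma;r)\le1/r$, the convergence in Theorem \ref{conc} also holds in $L^1$. If $\sigma\ne0$ has compact support in $\Half$, Lemma \ref{one} therefore gives
\begin{equation}\label{mean}
\E\,\Theta_\infty(\sigma)=\hat c\int(\Im z)^{d-2}(\sin\arg z)^{4a-1}\,d\sigma(z)>0 .
\end{equation}

To pass from a net of values of $a$ to all values, we need a modulus of continuity for the trace. We first compare two flows deterministically.

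\begin{lemma}\label{stable}
Let $a,\tilde a\in I$ and $t<T^a_z$. Mark the quantities belonging to $\tilde a$ with a tilde, and let $v=\min_{u\le t}S_u$. There is $c>0$ such that if
\[ |\tilde a-a|\le\frac{c\,v\,\Upsilon_t}{(1+s_t)^2\,\Im z}, \]
then $t<\tilde T_z$, and for all $u\le t$ we have $|\tilde s_u-s_u|\le1$ and $\tilde S_u\asymp S_u$.
\end{lemma}

\begin{proof}
Subtracting the two Loewner equations and solving the resulting linear equation gives
\[ \tilde Z_u-Z_u=(\tilde a-a)\int_0^u\exp\Big(-a\int_x^u\frac{dy}{Z_y\tilde Z_y}\Big)\frac{dx}{\tilde Z_x}. \]
Let $\delta=1/(10(1+s_t))$. Up to the first time that $|\tilde Z-Z|=\delta|Z|$, the exponential has modulus at most $C|g_u'(z)/g_x'(z)|$, by \eqref{flow}. Since $|Z|/|g'|=\Upsilon/S$, up to that time
\[ \frac{|\tilde Z_u-Z_u|}{|Z_u|}\le C|\tilde a-a|\int_0^u\frac{S_u\Upsilon_x}{\Upsilon_uS_x}\,ds_x\le C|\tilde a-a|\,\frac{s_t\,\Im z}{v\,\Upsilon_t}<\delta . \]
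So the inequality holds on all of $[0,t]$. It gives $|\tilde s_u-s_u|\le3\delta s_t\le1$, and then $\Im\tilde Z_u\asymp\Im Z_u$ by \eqref{flow}.
\end{proof}

In the next proof we bound $f_t'$ by running the forward flow from a grid of points, a device taken from Yuan \cite{Y}.

\begin{proposition}\label{trace}
Let $I\subset(1/2,\infty)$ be a compact interval. With probability one, for all $a\in I$ the trace exists, is simple, and lies in $\Half$ for $t>0$. Moreover, $(a,t)\mapsto\gamma^a(t)$ is H\"older continuous on $I\times[0,T]$ for every $T$.
\end{proposition}

\begin{proof}
Fix $\lambda$ with $1<\lambda<4a-1$ on $I$, let $\eta=(\lambda-1)/10$, and let $C_1$ be large. Let $E_k(a,z)$ be the event that for some $t<T_z$ we have $S_t\ge1/C_1$ and
\[ \min_{u\le t}S_u\le C_1e^{-k}\qquad\mbox{or}\qquad c_0s_t\ge\lambda k-C_1 . \]
By Lemma \ref{super}, $\Prob(E_k(a,z))\le Ce^{-\lambda k}$. Let $a$ run over a grid in $I$ of mesh $e^{-(1+3\eta)k}$, and let $z$ run over a grid in $\{z\in\Half:|z|\le e^{\eta k}\}$ of mesh $e^{-2\eta k}$. There are $O(e^{(1+9\eta)k})$ pairs. So with probability one, for all large $k$, none of these events occurs.

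We claim that for some $u_0>0$ and all sufficiently small $y$,
\begin{equation}\label{deriv}
y\,|(f^a_t)'(U_t+iy)|\le y^{u_0},\qquad a\in I,\ t\le T.
\end{equation}
Suppose this fails at $(a,t,y)$, and consider the flow from $z_0=f_t^a(U_t+iy)$. The point $z_0$ lies in a bounded set depending only on $I$, $T$ and $U$. We have $S_t=1$ and $\Im z_0\ge\Upsilon_t>y^{u_0}$. Let $k$ be the integer part of the larger of $-\log\min_{u\le t}S_u$ and $c_0s_t/\lambda$. If $u_0\le1/2$, then \eqref{flow} gives $k\ge c\log(1/y)$. Hence $\Upsilon_t\ge e^{-\eta k}$ if $u_0$ is small enough.

For small $y$, the grid point $z$ nearest to $z_0$ is within hyperbolic distance one of $z_0$ in $H_t$, and so in every $H_u$ with $u\le t$. Replacing $z_0$ by $z$ thus changes $\log S_u$, $\log\Upsilon_u$ and $s_u$ by $O(1)$. Lemma \ref{stable} now applies to $z$ and the grid value $\tilde a$ nearest to $a$. It shows that $E_k(\tilde a,z)$ occurs, if $C_1$ was chosen large enough. This is impossible for small $y$, which proves \eqref{deriv}.

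Let $\Im\zeta=y\le1$, $t\le T$ and $z=f_t(\zeta)$. We have
\[ \partial_tf_t(\zeta)=-\frac{af_t'(\zeta)}{\zeta-U_t},\qquad \partial_af_t(\zeta)=-\int_0^t\frac{du}{g_u'(z)Z_u(z)} . \]
Since $\Upsilon_u\le\Im z\le\sqrt{1+2aT}$, both of these and $f_t'(\zeta)$ are at most $C_Ty^{-2}$ in modulus. Together with \eqref{deriv}, this shows that the traces exist and that, with a random constant $C$,
\[ |\gamma^a(t)-\gamma^{\tilde a}(\tilde t)|\le Cy^{u_0}+Cy^{-2}\big(|a-\tilde a|+|t-\tilde t|^{1/3}\big) \]
for all small $y$. Optimizing over $y$ gives H\"older continuity.

For simplicity of the curves we argue as in \cite[Theorem 3.9]{FTY}. For real $x\ne0$, $|Z^a_t(x)|$ increases with $a$, and for $a=1/2$ it never vanishes. Hence, for every rational $s$ and every $a\in I$, the trace driven by $U_{s+\cdot}-U_s$ meets $\R$ only at $0$. If $t_1<t_2$ and $\gamma^a(t_2)\in\gamma^a[0,t_1]\cup\R$, it follows that $\gamma^a(t_2)=f_s^a(U_s)=\gamma^a(s)$ for all rational $s\in(t_1,t_2)$. This is impossible, since a trace is not constant on any interval.
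\end{proof}

We will move between nearby parameters with an elementary comparison. Let $\Delta,\tilde\Delta$ be functions on a space with a measure $\sigma$ of mass at most one. If $\rho$ is small, $|\Delta-\tilde\Delta|\le\rho^2$, $|d-\tilde d|\le\rho^2$, and $\rho_\pm=\rho\pm\rho^2$, then
\begin{equation}\label{sandwich}
\rho_-^{\tilde d-2}\sigma\{\tilde\Delta<\rho_-\}-C\rho^{d-1}\le\rho^{d-2}\sigma\{\Delta<\rho\}\le\rho_+^{\tilde d-2}\sigma\{\tilde\Delta<\rho_+\}+C\rho^{d-1}.
\end{equation}
From now on we decrease $\theta$ in Theorem \ref{conc}, if necessary, so that $\theta\le d-1$ on $I$.

\begin{proposition}\label{net}
Let $I$ be a compact subinterval of $(1/2,\infty)$ or a single point of $(1/4,\infty)$, and let $\alpha,\theta$ be as in Theorem \ref{conc}. Let $\mathcal M_n$ be deterministic finite sets of $\alpha$-admissible measures with $\log\#\mathcal M_n=O(e^{\theta n/2})$. With probability one, for every $T$ and all sufficiently large $n$,
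\[ |\Theta^a_t(\sigma;\rho)-\Theta_t^a(\sigma;\rho')|\le Ce^{-\theta n} \]
for all $a\in I$, $\sigma\in\mathcal M_n$, $t\le T$ and $\rho,\rho'\in[e^{-n-3},e^{-n}]$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{conc} with $r=2e^{-n}$ to every $\sigma\in\mathcal M_n$ and every $\tilde a$ in a grid in $I$ of mesh $e^{-n^2}$. By the Borel-Cantelli lemma, for large $n$ none of the exceptional events occurs. If $I$ is a point we are done. Otherwise let $\tilde a$ be the grid value nearest to $a$. By Proposition \ref{trace}, $|\Delta_t^a-\Delta_t^{\tilde a}|\le e^{-3n}$ for all $t\le T$ once $n$ is large, and we use \eqref{sandwich}.
\end{proof}

By Brownian scaling and linearity, the proposition also applies to measures that are supported in a fixed bounded set and satisfy the admissibility bounds up to a fixed constant factor.

\begin{proof}[Proof of Theorem \ref{main}]
Let $I$ be a compact subinterval of $(1/2,\infty)$, or let $I=\{1/2\}$. In the second case the trace exists and is simple by \cite{RS}. We will use only countably many such $I$.

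\emph{Existence and continuity.} Apply Proposition \ref{net} with $\alpha=1$ to area on $\{z\in\Half:|z|\le R\}$, for each integer $R$. The part of the strip $\{|\Im z|\le r\}$ within distance $R$ of the origin contributes only $O(r^{d-1})$ to the approximate content. Summing over $n$, we find that $\Theta_t^a=\Cont_d(\gamma^a[0,t])$ exists. The error at scale $r$ is at most a random constant times $r^\theta$, uniformly in $a\in I$ and $t\le T$.

By \eqref{sandwich}, it follows that $|\Theta_t^a-\Theta^{\tilde a}_{\tilde t}|$ is at most a random constant times $r^\theta$ whenever $|d-\tilde d|\le r^2$ and the sets $\gamma^a[0,t]$, $\gamma^{\tilde a}[0,\tilde t]$ are within Hausdorff distance $r^2$. So $\Theta^a_t$ is continuous in $t$. If $I\subset(1/2,\infty)$, it is H\"older continuous in $(a,t)$ by Proposition \ref{trace}.

Let $0<s<t$. By subadditivity, the lower content of $\gamma^a[s,t]$ is at least $\Theta_t^a-\Theta_s^a$. For $s'<s$ this arc is disjoint from $\gamma^a[0,s']$, so its upper content is at most $\Theta^a_t-\Theta^a_{s'}$. Letting $s'\uparrow s$ shows that its content is $\Theta_t^a-\Theta_s^a$.

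\emph{Positivity.} Fix $a_0\ge1/2$. By \eqref{mean} and the uniformity in $t$ in Theorem \ref{conc}, $\Prob\{\Theta_t^{a_0}>0\}>0$ for some $t$. If $a_0>1/2$, continuity gives a compact neighborhood $J$ of $a_0$ with $\Prob\{\min_J\Theta_t^a>0\}>0$. If $a_0=1/2$, take $J=\{1/2\}$. By scaling, this probability does not depend on $t$. The events decrease as $t\downarrow0$, so Blumenthal's zero-one law shows that the probability is one. By scaling again, $\min_J\Theta_t^a\to\infty$ as $t\to\infty$. Countably many such $J$ cover $[1/2,\infty)$.

Apply this to the traces $\tilde\gamma^a$ driven by $U_{s+\cdot}-U_s$, for rational $s$. For every $a\ge1/2$ and $t>s$, some arc $\tilde\gamma^a[u,t-s]$ with $u>0$ has positive content. This arc is a compact subset of $\Half$. The map $f_s^a(U_s+\cdot)$ is bi-Lipschitz near it and sends it into $\gamma^a[s,t]$. Hence $\Theta^a_t>\Theta^a_s$. So each $\Theta^a$ is a homeomorphism of $[0,\infty)$. Joint continuity passes to the inverses, and hence to the naturally parametrized curves.

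\emph{Dimension.} Finite content gives $\dim_H\gamma^a[s,t]\le d$. For the lower bound, let $\mu^a$ be the image under $\gamma^a$ of the measure $d\Theta^a$ on $[0,T]$. Fix $\alpha\le1$ with $\alpha>2-d$ on $I$. For a closed dyadic square $Q\subset[-R,R]^2$ of side $\ell$, let $3Q$ be the concentric square of side $3\ell$, and let $\sigma_Q$ be $\ell^{\alpha-2}$ times area on $3Q\cap\Half$. These measures are $\alpha$-admissible up to a fixed factor.

Apply Proposition \ref{net} with $\mathcal M_n=\{\sigma_Q:\ell\ge e^{-n^2}\}$. Given a small $Q$, start from the trivial bound $\Theta^a_T(\sigma_Q;e^{-n})\le Ce^n$ at $n=\lceil\sqrt{\log(1/\ell)}\,\rceil$, and sum over the later scales. We get, uniformly in $a\in I$ and $Q$,
\[ \limsup_{r\downarrow0}\Theta^a_T(\sigma_Q;r)\le\ell^{-o(1)},\qquad\ell\downarrow0 . \]
The set of $t\le T$ with $\gamma^a(t)\in Q$ can be covered by finitely many disjoint closed intervals whose images lie in the interior of $3Q$. These images are disjoint, so $\mu^a(Q)\le\ell^{2-\alpha-o(1)}$. Since $\mu^a(\gamma^a[s,t])>0$ for $s<t\le T$, the mass distribution principle gives $\dim_H\gamma^a[s,t]\ge2-\alpha$ for all $a\in I$. Using short intervals $I$ with rational endpoints and rational $\alpha$, we can make $2-\alpha$ as close to $d$ as we wish.
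\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $I$ be as in Proposition \ref{net}, let $\alpha=1$, and fix an integer $k\ge6/\theta$. Let $\mathcal C_N$ be the set of maps $\psi:[0,1]\to\{\Im z\ge1/N\}$ with $C^k$ norm at most $N$ and $|\psi(x)-\psi(x')|\ge|x-x'|/N$. The images $\sigma_\psi$ of Lebesgue measure under these maps are $1$-admissible up to a factor depending on $N$. By the Kolmogorov-Tikhomirov bound \cite{KT}, $\mathcal C_N$ contains a $\delta$-net for the uniform norm with at most $\exp(C_N\delta^{-1/k})$ elements. Let $\mathcal M_n$ consist of the measures $\sigma_\psi$ for $\psi$ in such a net with $\delta=e^{-3n}$.

The function $\Delta_t$ is $1$-Lipschitz, so we can apply \eqref{sandwich} on $[0,1]$ to the functions $\Delta_t\circ\psi$. This extends the conclusion of Proposition \ref{net} to all $\psi\in\mathcal C_N$, for $\rho,\rho'\in[e^{-n-2},e^{-n-1}]$. Hence $\Theta_t^a(\sigma_\psi;r)$ converges at rate $r^\theta$, uniformly in $a\in I$, $t\le T$ and $\psi\in\mathcal C_N$. By \eqref{sandwich} again, the limit is continuous in these variables.

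The constant-speed parametrization $\psi$ of a smooth arc $\Gamma$ lies in some $\mathcal C_N$, and so do those of all nearby arcs. Thus $L_t(\Gamma)={\rm length}(\Gamma)\,\Theta_t(\sigma_\psi)$ exists and is continuous. Finally, for small $r$, a disk of radius $r$ centered on $\Gamma\cap\gamma[0,t]$ contains a part of $\Gamma$ of length at least $r$. So at most $(L_t(\Gamma)+1)\,r^{1-d}$ such disks can be disjoint. This bounds the Hausdorff measure in dimension $d-1=\kappa/8$.
\end{proof}

It remains to treat $4<\kappa<8$, that is, $1/4<a<1/2$. Let
\[ W_t^a(r)=\{z:\ \Im z>2r,\ \ \Upsilon^a_u(z)<r\mbox{ for some }u<t\wedge T^a_z\}. \]
By \eqref{koebe}, this set lies within distance $2r$ of $\Lambda^a_t$. For each $z$, the set of $a$ with $z\in W_t^a(r)$ is open. By Fatou's lemma, $\Area\,W_t^a(r)$ is therefore lower semicontinuous in $a$. The point of the next proposition is that the constants do not depend on $r$.

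\begin{proposition}\label{fill}
Let $I\subset(1/4,1/2)$ be a nondegenerate compact interval. There exist $c>0$ and $T<\infty$ such that for all sufficiently small $r$,
\[ \Prob\{\Area\,W_T^a(r)>c\mbox{ for some }a\in I\}\ge c . \]
\end{proposition}

\begin{proof}
We follow the boundary point $1$. Let $X=Z^a(1)$ and $\xi=\log(X/g'(1))$. \emph{In this proof, subscripts on $X$ and $\xi$ refer to the clock $s$ of this point.} Then $X_s=e^{\xi_s-as}$, and by It\^o's formula $\xi$ is a Brownian motion from $0$ with drift $\nu=2a-\frac12$. Note that $0<\nu<a$ and $2\nu<1$. Let $\nu_0$ be the value of $\nu$ at some $a_0\in I$. Fix a small $\eta>0$, and shrink $I$ around $a_0$ so that its length is at most $\eta$. Constants in $O(\eta)$ depend only on $a_0$. We will choose a large $N$ depending on $r$. The constants $c,C,K$ will depend on neither $r$ nor $N$.

\emph{Entering a bubble.} Let $\zeta$ be the first $s\ge N$ with $\xi_s\le0$. Let $G(a)$ be the event that $\zeta<\infty$, $\int_N^\zeta e^{-\xi_s}ds\le K$, and
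\begin{equation}\label{tube}
\begin{array}{ll}
|\xi_s-\nu s|\le K+\eta s,&\quad0\le s\le N,\\[2pt]
|\xi_{N+v}-\xi_N+\nu v|\le K+\eta v,&\quad0\le v\le\zeta-N .
\end{array}
\end{equation}
Let $M_s=1$ for $s\le N$ and $M_s=\exp\{2\nu(\xi_N-\xi_{s\wedge\zeta})\}$ for $s\ge N$. Weighting by this martingale changes the drift to $-\nu$ on $[N,\zeta]$. A Brownian motion with drift $-\nu$ has expected occupation density at most $1/\nu$, so the weighted mean of $\int_N^\zeta e^{-\xi_s}ds$ is at most $1/\nu$. We can therefore fix $K$ so that $\E[M_\zeta;G(a)]\ge1/2$ for all $N$ and $a\in I$.

For large $N$, on $G(a)$ we have $\xi_\zeta=0$, $\xi\ge-K$ on $[0,\zeta]$, and $\int_0^\zeta e^{-\xi_s}ds\le C$. The Loewner time $t_*=\int_0^\zeta X_s^2\,ds$ is at most $C$, since $\nu+\eta<a$. Also $\zeta-N\ge N_0+\eta N$, where $N_0=(1-O(\eta))N$ is deterministic and does not depend on $a$.

For $z$ near $1$, the Loewner equation gives
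\[ Z_t(z)-Z_t(1)=(z-1)\,g_t'(1)\,\exp\Big(a\int_0^t\frac{Z_u(z)-Z_u(1)}{Z_u(z)\,Z_u(1)^2}\,du\Big). \]
Let $|z-1|\le c_1$ with $c_1$ small. On $G(a)$, as long as the exponential has modulus at most $2$, the integral has modulus at most $4c_1\int_0^\zeta e^{-\xi_s}ds\le Cc_1$. So this remains true up to time $t_*$. As $\xi_\zeta=0$, the map $\varphi=Z_{t_*}/X_\zeta$ satisfies $|\varphi(z)-z|\le c_1/100$ for these $z$. Let $D$ and $D'$ be the disks about $1+ic_1/2$ of radii $c_1/8$ and $c_1/4$. Then $\varphi(D)\subset D'$, and $|\varphi'|\ge1/2$ on $D$.

\emph{Filling it.} Take a simple curve from $0$ into $\Half$ that passes within $r/10$ of every point of $D'$. By continuous dependence and compactness, every driving function uniformly close to that of this curve makes $\Upsilon$ fall below $r/2$ at each point of $D'$, and keeps $Z(1)$ away from zero. Changing $a$ only rescales time linearly. Now consider the increments of $U$ after $t_*$, scaled by $X_\zeta^{-1}$ in space and $X_\zeta^{-2}$ in time. They form a Brownian motion independent of $\F_{t_*}$. Let $E(a)$ be the event that $G(a)$ holds and this Brownian motion lies in the neighborhood just described.

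There are $h,p_0>0$, depending on $r$ but not on $a$ or $N$, with the following properties. On $G(a)$ the conditional probability of $E(a)$ given $\F_{t_*}$ is a number $p(a)\ge p_0$. The attempt ends at a stopping time $\tau\le t_*+hX_\zeta^2$, and on $E(a)$ we have $Z_t(1)\ge X_\zeta/h$ for $t_*\le t\le\tau$. Since $X_\zeta\le e^{-aN}$, for large $N$ the time $\tau$ is less than a constant $T$. So for small $r$ we have $D\subset W_T^a(r)$ on $E(a)$.

Let $Y(a)=1_{E(a)}M_\zeta/p(a)$, so that $1/2\le\E\,Y(a)\le1$. We claim that, for $N$ large enough,
\begin{equation}\label{two}
\E[Y(a)Y(\tilde a)]\le C\,\delta^{-2\nu_0-O(\eta)},\qquad\delta=\tilde a-a>0 .
\end{equation}
Since $2\nu_0<1$, the right side is integrable over pairs in $I$ if $\eta$ is small. The second moment inequality then gives $\Prob\{\int_IY(a)\,da>0\}\ge c$, which proves the proposition.

\emph{Proof of \eqref{two}.} Mark the quantities belonging to $\tilde a$ with a tilde. Let
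\[ v=\frac{\log(1/\delta)+C_1}{\nu-2\eta}, \]
with $C_1$ large. Suppose first that $v>N_0$. Once $e^{\eta N}\ge1/p_0$, \eqref{tube} gives
\[ Y(\tilde a)\le Ce^{(2\nu_0^2+O(\eta))N}\le C\delta^{-2\nu_0-O(\eta)}, \]
and \eqref{two} follows.

Now suppose that $v\le N_0$ and that $E(a)$ holds. We show that at time $\tau$ the clock for $\tilde a$ is at most $N+v+1$. At equal Loewner times $\tilde X\ge X$, so that clock runs more slowly than the clock for $a$. The gap $P=\tilde X-X$ satisfies
\[ \frac{dP}{dt}=\frac{\tilde a}{\tilde X}-\frac aX\ \ge\ \max\Big\{\frac\delta X-\frac{\tilde aP}{X^2},\ -\frac1X\Big\}. \]
Let $t_1$ be the Loewner time at which the clock for $a$ equals $N+v$. The first bound, together with \eqref{tube}, gives
\[ P(t_1)\ge\delta\int_N^{N+1}X_s\,e^{-\tilde a(N+v-s)}\,ds\ge c\,\delta\,X_N\,e^{-(a+\eta)v}. \]
Since $\zeta\ge N+v+\eta N$, for large $N$ we also get from \eqref{tube} that
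\[ R:=\int_{t_1}^\tau\frac{dt}X\le\int_{N+v}^\zeta X_s\,ds+h^2X_\zeta\le C\,X_N\,e^{-(a+\nu-\eta)v}. \]
By the choice of $v$, $P(t_1)\ge2R$. The second bound on $dP/dt$ now gives $\tilde X\ge P\ge R$ on $[t_1,\tau]$. Hence $\int_{t_1}^\tau\tilde X^{-2}dt\le\int_{t_1}^\tau(RX)^{-1}dt=1$, as required.

On $G(\tilde a)$ we have $\tilde\zeta>N+v+1$, so the attempt for $\tilde a$ begins after $\tau$. Averaging over that attempt cancels the factor $1/p(\tilde a)$. By optional stopping, on $E(a)$ the conditional expectation $\E[Y(\tilde a)\mid\F_\tau]$ is at most the value of $\tilde M$ at Loewner time $\tau$. It vanishes unless $\tilde\xi$ has satisfied \eqref{tube} up to that time. It is therefore at most
\[ C\exp\{2\tilde\nu(\tilde\nu+\eta)v\}\le C\delta^{-2\nu_0-O(\eta)}. \]
Since $Y(a)$ is $\F_\tau$-measurable, this proves \eqref{two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
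Let $O_n$ be the set of $a\in(1/4,1/2)$ such that $\Area\,W^a_{1/n}(r)>r^{1/n}$ for some $r<1/n$. It is open by lower semicontinuity. If $a\in\bigcap_nO_n$, then $\Lambda_t^a$ has upper box dimension $2$ for every $t>0$. By Baire's theorem, it suffices to show that for each interval $I$ with rational endpoints, with probability one $I$ meets every $O_n$.

By Proposition \ref{fill}, with probability at least $c$ there are infinitely many integers $m$ with $\sup_{a\in I}\Area\,W_T^a(1/m)>c$. This event belongs to $\F_T$. By scaling and Blumenthal's zero-one law, with probability one there are arbitrarily small $\rho>0$ such that
\[ \sup_{a\in I}\Area\,W^a_{\rho^2T}(\rho/m)>c\rho^2\qquad\mbox{for infinitely many }m. \]
Choosing such a $\rho$ with $\rho^2T\le1/n$, and then $m$ large, gives a point of $I\cap O_n$.
\end{proof}

\section{Open problems}

Theorem \ref{main} includes $\kappa=4$ for the content and the dimension, but not for continuity in $\kappa$. We do not know whether $\Theta_t^\kappa\to\Theta^4_t$ with probability one as $\kappa\uparrow4$. The H\"older exponent obtained in Proposition \ref{trace} tends to zero there. Some further questions are the following.
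\begin{itemize}
\item What is the Hausdorff dimension of the set of $\kappa\in(4,8)$ for which $\Lambda^\kappa_1$ has upper box dimension $2$? Are there values of $\kappa<8$ for which the trace exists but has Hausdorff dimension different from $1+\kappa/8$?
\item For each $\kappa$, the proof of Theorem \ref{local} uses only finitely many derivatives of the arc. What is the least smoothness for which the theorem holds?
\item Is $\kappa\mapsto\Theta_t^\kappa$ differentiable for small $\kappa$?
\end{itemize}

\end{document}
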